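# Exact envy-freeness up to any k goods for every number of agents

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ashuri, Gkatzelis and Sgouritsa proved that EF2X allocations exist for four agents with cancelable valuations. We improve this in two directions. First, every instance with $n$ additive agents has a complete, exact EF$k$X allocation with $k$ polynomial in $n$ and independent of the number of goods. Second, EF2X exists for four agents when only two valuations are cancelable and one agent chooses her bundle freely. The second result extends to any number of agents if all but three share a valuation.

## 1. Introduction

Let $M$ be a set of $m$ indivisible goods. All valuations $v_i:2^M\to\mathbb R_{\ge0}$ are monotone. Write $S+g$ and $S-g$ for adding and deleting a good. A valuation is *cancelable* if $v(S)\le v(T)$ implies $v(S+g)\le v(T+g)$ for all $g\notin S\cup T$. Additive valuations are cancelable.

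An *allocation* is a partition $(X_1,\dots,X_n)$ of all of $M$. It is *EF$k$X for agent $i$* if
$$v_i(X_i)\ge v_i(X_j\setminus S)\quad\text{for all } j \text{ and all } S\subseteq X_j \text{ with } |S|=k.$$
It is EF$k$X if this holds for every $i$. The case $k=1$ is EFX. The deleted goods may have value zero.

### Previous results

EFX exists for three additive agents [7], for three agents of whom one is MMS-feasible [1], and for three types of additive agents [12]. It can fail for submodular valuations [2].

Akrami, Rezvan and Seddighin introduced EF$k$X and proved EF2X for restricted additive valuations [3]. Ashuri, Gkatzelis and Sgouritsa [6] proved EF2X for four agents, three of them cancelable, and gave a pseudopolynomial algorithm.

For general additive instances, the known guarantees for complete allocations are approximate. Filos-Ratsikas, Kalantzis and Wang [9] obtained EF$k$X up to a factor $(k+1)/(k+2)$ for $k\ge2$. Amanatidis, Korfiati, Matiatos and Voudouris [4] improved the factor to $(\sqrt{4k^2+1}-1)/(2k)$. To our knowledge, even for five additive agents, exact EF$k$X was not known for any $k$ independent of $m$.

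### New results

**Theorem 1.** There is a function $k(n)=O(n^{74})$ such that every instance with $n$ additive agents has an EF$k(n)$X allocation.

**Theorem 2.** Let $n\ge4$. Suppose two agents have cancelable valuations and $n-3$ further agents share an arbitrary monotone valuation. Then $M$ has a partition into $n$ bundles with the following property. Whichever bundle the remaining agent takes, the other bundles can be assigned so that the allocation is EF2X for the other $n-1$ agents.

For integer values at most $V$, given by value oracles, this partition can be found in time polynomial in $n$, $m$ and $V$.

For $n=4$, Theorem 2 strictly strengthens the main theorem of [6]. It needs two cancelable valuations instead of three. One agent is fully envy-free and need not reveal her valuation, so she is *secretive* in the sense of [5].

Theorem 1 is an existence result, and we have not optimized its exponent. We do not settle EF2X for five arbitrary additive agents, or whether $k$ can be independent of $n$. The two proofs are independent, and we give the shorter one first.

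## 2. Proof of Theorem 2

The potential, the cut-and-choose step and the swaps below come from [1, 6], building on [13]. The main step is Lemma 4, which involves only the two cancelable agents.

Call these agents 1 and 2, and write $\preceq_i$ for the preference of $i$. Cancelability lets us add weak comparisons: if $S\preceq_i T$, $S'\preceq_i T'$, and $S\cup T$ is disjoint from $S'\cup T'$, then $S\cup S'\preceq_i T\cup T'$.

Fix a strict order $<_i$ on the goods that refines $\preceq_i$. In a comparison made by $i$, let $S^*$ denote $S$ without its two $<_i$-lowest goods, with $S^*=\emptyset$ if $|S|\le2$. This is a best set obtainable by deleting two goods from $S$. Adding a good, or replacing a good by a weakly better one, weakly improves both $S$ and $S^*$.

Fix a set $U$ of goods and sets $T_1,T_2$ disjoint from $U$. A *pair* gives the two agents disjoint subsets of $U$. We write $\{i,j\}=\{1,2\}$, where $i$ holds $A$ and $j$ holds $B$. The pair is *valid* if
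$$A\succeq_i T_i,\qquad A\succeq_i B^*,\qquad B\succeq_j T_j,\qquad B\succeq_j A^*.$$
A good $g\in U$ is *spare* if some pair avoiding $g$ is valid with $T_1+g,T_2+g$ in place of $T_1,T_2$.

**Lemma 3.** There is a valid partition of $U$ in each of these cases:

(a) each agent $i$ can split $U$ into two parts that are both $\succeq_i T_i$;

(b) there is a valid pair.

*Proof.* (a) Agent 1 starts from her split. While one part minus some good is strictly better than the other part, she moves that good. The lexicographic minimum of (value, size) over the two parts increases, so this terminates. Both parts then satisfy her conditions.

Agent 2 takes the part she prefers. Suppose both parts were worse for her than both parts of her own split. Write the two splits as $(C_1\cup C_3,\,C_2\cup C_4)$ and $(C_1\cup C_2,\,C_3\cup C_4)$, respectively. Cancelability would give both $C_3\prec_2C_2$ and $C_2\prec_2C_3$. Hence her part is $\succeq_2T_2$.

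(b) Let $S=U\setminus(A\cup B)$. If $B\succeq_jA\cup S$, give $S$ to $i$. If $A\succeq_iB\cup S$, give $S$ to $j$. Otherwise (a) applies, with the split $(A,B\cup S)$ for $i$ and $(A\cup S,B)$ for $j$. ∎

In a valid partition, call $i$ *low* if $T_i\succeq_iA^*$ and $T_i\succeq_iB^*$. If she is not low, call her *rich* when $A^*\succeq_iB^*$ and *crossed* otherwise. She *can switch* if $B\succeq_iT_i$ and $B\succeq_iA^*$. A crossed agent can always switch. The partition is *flexible* if one agent is low and the other is low or can switch.

**Lemma 4.** If there is a valid pair, then there is a spare good or a flexible valid partition.

*Proof.* Suppose there is neither. If $i$ is rich and $a$ is her lowest good in $A$, then $A^*\succ_iT_i$, and hence
$$A-a\succeq_iT_i+a.\tag{1}$$

A *swap* exchanges $g\in A$ and $h\in B$, where $g<_ih$ and $h<_jg$. Swaps preserve validity, bundle sizes and richness. Each swap increases the sum of $i$'s ranks in $A$. So after at most $m^2$ swaps none is possible, and we call the partition *stable*.

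*The agents are never both rich.* Otherwise we may assume stability. Let $a$ and $b$ be their respective lowest goods in $A$ and $B$. By stability and symmetry, assume $b<_ia$. By (1) for both agents, the pair $(A,B-b)$ shows that $b$ is spare.

*Every valid partition has a rich agent.* Otherwise, since it is not flexible, both agents are crossed. Exchanging their bundles gives a valid partition in which both are rich.

A valid partition exists by Lemma 3. Choose one with a rich agent $i$ so that $|A|$ is minimum, and make it stable. Let $a$ be $i$'s lowest good in $A$.

Suppose first that $A-a\succeq_i(B+a)^*$. Then $(A-a,B+a)$ is valid, and by minimality its rich agent is $j$. Let $b$ be $j$'s lowest good in $B+a$. Either $b=a$, or $b<_ja$ and stability gives $b<_ia$. By (1) for both agents, the pair $(A-a,B+a-b)$ shows that $b$ is spare. Therefore
$$(B+a)^*\succ_iA-a.\tag{2}$$

In particular $B+a\succ_iA-a\succeq_iA^*+a$. So $B\succ_iA^*\succ_iT_i$, and $i$ can switch. Thus $j$ is not low, and she must be crossed. Let $a',a''$ be $j$'s two lowest goods in $A$, and put $A^\circ=A-a'-a''$. Then
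$$A^\circ\succ_jT_j,\qquad A^\circ\succ_jB^*.\tag{3}$$
Also, since $a$ is lowest for $i$,
$$A^\circ+a'\preceq_iA-a,\qquad A^\circ+a''\preceq_iA-a.\tag{4}$$

**Case 1: $a$ is one of $i$'s two lowest goods in $B+a$.** Let $b$ be the other. By (1) and (2), $B-b\succ_iA-a\succeq_iT_i$.

From $\{a',a'',b\}$, each agent picks her highest available good. Agent $i$ picks first if $b$ is her highest, and otherwise $j$ picks first. Let $y$ be $i$'s pick, $x$ be $j$'s pick, and $g$ be the remaining good. Give $B-b+y$ to $i$ and $A^\circ+x$ to $j$. These sets are $\succeq_iT_i+g$ and $\succeq_jT_j+g$, respectively.

Agent $i$ weakly prefers one of $a',a''$ to $x$. By (4), she has no envy.

If $y=b$, then (3) gives the remaining condition for $j$. Otherwise $y\preceq_jx$. Deleting two goods from $B-b+y$ leaves a subset of $B'+y$, where $B'$ is $B$ minus two goods. By (3), $B'+y\preceq_jA^\circ+x$. In both situations $g$ is spare.

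**Case 2: $i$'s two lowest goods in $B+a$ both lie in $B$.** Name them $x,g$ so that $g\preceq_jx$. Both are $\preceq_ia$. Partition $U-g$ into
$$Y=B-x-g+a'+a'',\qquad Y'=A^\circ+x.$$
By (1)–(4),
$$Y\succ_iA-a\succeq_iT_i+g,\qquad A-a\succeq_iY',\qquad Y'\succeq_jT_j+g.$$
If $Y'\succeq_jY$, the pair $(Y,Y')$ shows that $g$ is spare. Otherwise both parts of $(Y,Y')$ are $\succeq_jT_j+g$. Both parts of $(A-a,B+a-g)$ are $\succeq_iT_i+g$. Lemma 3(a), applied to $U-g$ with these thresholds, again shows that $g$ is spare. ∎

*Proof of Theorem 2.* Let $v_0$ be the shared valuation. The *key* of a set $S$ is $(v_0(S),|S|)$, ordered lexicographically.

A *configuration* consists of $n$ disjoint bundles, not necessarily covering $M$. Each of agents 1 and 2 may hold one bundle, and the other bundles are *free*. Each holder must weakly prefer her bundle to every free bundle and be EF2X toward the other holder, if there is one.

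Choose a configuration that maximizes the minimum key $t$ of a free bundle. Subject to this, minimize the number of free bundles with key $t$. Below, $O$ denotes a free bundle with key $t$, and $T_i$ denotes $i$'s favorite free bundle.

We may assume there are two holders. If there is none, let agent 1 take her favorite bundle. If only $i$ holds a bundle $A$ and $T_j\succeq_jA^*$, let $j$ take $T_j$. If instead $A^*\succ_jT_j$, let $a$ be $j$'s lowest good in $A$. Replace $i$ by $j$, who holds $A-a$, and add $a$ to $O$. Since $A-a\succeq_jT_j+a$, this is a better configuration, which is impossible.

Replace each free bundle with key above $t$ by a minimal subset with key above $t$. Now every proper subset of a free bundle has key at most $t$.

Let $U$ be the set of goods outside the free bundles. A spare good could be added to $O$ to give a better configuration. So Lemma 4 gives a flexible valid partition $(A,B)$ of $U$.

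Suppose $A-x-y$ has key above $t$, where $x,y\in A$ are distinct and $y\preceq_jx$. Make $A-x-y$ free, add $y$ to $O$, and let $j$ be the only holder, with $B+x$. Since $B\succeq_jA^*$ and $B+x\succeq_jT_j+y$, this is a better configuration. So there are no such $x,y$, and the same holds for $B$. Hence an agent with valuation $v_0$ is EF2X with any free bundle.

Let the last agent choose. If she takes a free bundle, $i$ and $j$ keep theirs. Otherwise, name the agents so that $i$ is low and $j$ is low or can switch.

- If she takes $A$, then $i$ takes $T_i$.
- If she takes $B$ and $j$ is low, then $j$ takes $T_j$.
- If she takes $B$ and $j$ is not low, then $j$ takes $A$ and $i$ takes $T_i$.

In every case $n-3$ free bundles remain for the agents with valuation $v_0$.

For the running time, treat each better configuration as an improving step. There are at most $n(m+1)(V+1)$ such steps. In Lemma 4, the minimal choice of $A$ can be replaced by at most $m$ rounds of stabilizing and moving $a$. Lemma 3 needs at most $(m+1)(V+1)$ moves. ∎

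## 3. Tools for Theorem 1

From now on, valuations are additive and $n\ge2$. We may assume all values are positive: add $\eta>0$ to every value, let $\eta\to0$, and use that there are finitely many allocations.

A *portion* is a nonnegative vector $x$ of amounts of goods. For any function $f$ on goods, put $f(x)=\sum_gf(g)x(g)$. An agent's *envy* toward a bundle is its value minus that of her own bundle. Her *advantage* over it is the negative of this. Bundles keep their identities when their contents or holders change.

We use two published results.

**Charity theorem [8].** There is an EFX allocation of all but at most $n-1$ goods in which nobody envies the set of unallocated goods.

**Assignment prices [15].** For any real matrix of buyer–object values, there are a matching and nonnegative prices, zero on unmatched objects, such that each buyer's outcome maximizes value minus price. Buying nothing is allowed and is worth zero.

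The next lemma is a form of the subsidy argument of Halpern and Shah [10].

**Lemma 5.** Let $D$ be a nonzero portion, and suppose each agent $i$ has envy at most $d_i\,v_i(D)$, where $d_i\ge0$. All envy can be removed by permuting the bundles and adding $t_jD$ to each bundle $j$, where $0\le t_j\le\sum_id_i$. The initial values of the bundles may be arbitrary real numbers.

*Proof.* Let $a_{ij}\le d_i$ be $i$'s envy toward bundle $j$, divided by $v_i(D)$. Choose an assignment $\pi$ maximizing $\sum_ia_{i\pi(i)}$. This sum is nonnegative. Give the arc $i\to l$ weight $a_{i\pi(l)}-a_{i\pi(i)}$, so that no cycle has positive weight.

Let $t_{\pi(i)}$ be the maximum weight of a simple path starting at $i$, allowing the empty path. These amounts remove all envy. Every simple path has weight at most $\sum_i(d_i-a_{i\pi(i)})\le\sum_id_i$. ∎

**Lemma 6.** Suppose portions $x_1,\dots,x_b$ partition a set of goods, each worth at most $\theta$ to every agent. Then this set has an integral partition with $X_j\subseteq\operatorname{supp}x_j$ and $|v_i(X_j)-v_i(x_j)|\le nb\theta$ for all $i,j$.

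*Proof.* Consider the polytope of fractional partitions that respect these supports and preserve all $nb$ values $v_i(x_j)$. It has one equation per good and $nb$ further equations. A vertex therefore splits at most $nb$ goods. Give each split good to a part containing some of it. ∎

The last tool distributes goods on which a group of agents nearly agrees. It extends envy-cycle elimination [11] by keeping one prescribed bundle unenvied. Put $\kappa=\exp(4/n)<8$.

**Lemma 7.** Suppose at most $n$ agents hold one bundle each, with envy at most $E$. Call one bundle the *dump*. Let $R$ be a set of further goods with sizes $0<s(g)\le E$, such that
$$s(g)/\kappa\le v_i(g)\le s(g)\ \text{ for all these agents},\qquad s(R)\ge165n^3E.$$
Then we can distribute $R$ and permute the bundles so that nobody envies the dump, and the envy toward any other bundle $j$ is at most $3\gamma_j$. Here $\gamma_j$ is the smallest size added to $j$, or the largest size in $R$ if nothing is added.

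*Proof.* Hand out $R$ in nonincreasing order of size, in two phases.

**Phase 1.** Each bundle $j$ has a turn, with the dump last. During its turn, repeat the following. Eliminate envy cycles. If $j$ is unenvied, end the turn. Otherwise, add the next good to an unenvied bundle from which an envy path leads to $j$.

Utilities never decrease, and envy stays at most $E$. After $j$'s turn, any envy toward $j$ is at most the size of the last good added to it.

We show that $R$ does not run out. During its own turn, $j$ receives nothing. Suppose that, at some point in this turn and for some $x\ge0$, the bundles in a nonempty set $\mathcal T$ have each received total size above $\kappa(x+3E)$, and all others at most $x$.

Just before the last addition to $\mathcal T$, each of its bundles had received more than $\kappa(x+2E)$. Consider an agent who began the turn holding a bundle in $\mathcal T$, with value $u$. She now values that bundle above $u+x+2E$, so her utility exceeds $u+x+E$. She values every bundle outside $\mathcal T$ at most $u+x+E$. Hence she holds a bundle in $\mathcal T$ and envies none outside it. By counting, these agents are all the holders of $\mathcal T$. So no envy path leads from $\mathcal T$ to $j$, a contradiction.

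The sorted amounts received in one turn therefore satisfy $a_1=0$ and $a_{q+1}\le\kappa(a_q+3E)$. Each is at most $3n\kappa^nE<164nE$. All turns together use less than $164n^3E$.

**Phase 2.** The dump is now unenvied, and we keep it so. For the next good $g$, apply the first applicable rule until $g$ is placed.

1. If the envy toward some non-dump bundle is at most $s(g)$ for every agent, add $g$ to that bundle.
2. If the dump stays unenvied after adding $g$, add $g$ to it.
3. Otherwise, choose for each non-dump bundle an agent whose envy toward it exceeds $s(g)$. For the dump, choose an agent other than its holder who would envy it after adding $g$. These choices contain a cycle. Rotate the bundles along it.

In rule 3, an agent moving to a non-dump bundle gains more than $s(g)$. An agent moving to the dump loses less than $s(g)$. Total utility increases, so only finitely many rotations occur. The dump remains unenvied, because only its new holder can lose utility.

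Between two moves to the dump, an agent must leave it. Since sizes do not increase, her gain on leaving exceeds her next loss. So, from any time when the current size is $s$, no utility ever drops by more than $s$ in total.

Just after rule 1 is applied, the envy toward the recipient is at most $2s(g)$. A bundle receiving nothing in this phase starts it with envy at most $\gamma_j$. In both cases the later losses are at most $\gamma_j$, and the bound follows. ∎

## 4. Proof of Theorem 1

We keep polynomially many goods indivisible and temporarily treat the rest as divisible. Steps 1 and 2 build a nearly envy-free partial allocation with a large unallocated pool. Steps 3 and 4 group the agents into classes that nearly agree, and give each agent a strict advantage over all other classes. Turning disagreement into an advantage is an idea from envy-free cake cutting [14]. Step 5 rounds the allocation and applies Lemma 7 within each class.

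Set
$$\varepsilon=\frac1{10^5n^7},\quad c=\frac{\varepsilon}{4n^4},\quad\delta=\frac c{36n^2},\quad\sigma=\frac\delta{16n^5},\quad r=\frac{\sigma\delta}{20},$$
$$L=\lceil10^4n^5/r\rceil,\qquad K=5L^2,\qquad k=2n^2K+4nL+n+24.$$
Then $L=O(n^{36})$ and $k=O(n^{74})$. Assume $m>k$, since otherwise every allocation is EF$k$X.

### Step 1. Creating a pool

Run round robin, with each agent picking her favorite remaining good, in three stages.

- The first $nK$ rounds produce a set $Z_0$. Everyone values $Z_0$ at least as much as any $nK$ goods outside it.
- The next $nK$ rounds give each agent $nK$ goods, which we divide into her $n$ *blocks* of size $K$. Let $\mu_i$ be $i$'s largest value for a good remaining after this stage.
- The next $4L$ rounds give each agent $i$ a set $B_i$. Let $\theta_i\le\mu_i$ be her largest value for a good still remaining.

Let $Z$ be the set of all picked goods, so that $k=|Z|+n+24$. Call the other goods *small*. Only small goods will be divided.

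Merge $Z$ into one good and apply the charity theorem. If some agent holds exactly $Z$, give her the unallocated goods too. Her bundle has at most $k$ goods, and EFX holds toward every other bundle, so we are done.

Otherwise, let $h$ be the holder of $Z$, or any agent if $Z$ is unallocated. The other agents hold bundles $Y_i$ of small goods. With $u_i=v_i(Y_i)$, the charity theorem gives
$$u_i\ge v_i(Z),\qquad v_i(Y_j)\le u_i+\theta_i\qquad(i,j\ne h).\tag{5}$$
Keep only these $n-1$ bundles.

**Auctions.** For each $l\ne h$, auction her $n$ blocks to these $n-1$ agents. Buyer $i$ uses the valuation $v_i/u_i$, and the reserve price is $K\mu_l/u_l$. That is, apply the assignment theorem after subtracting the reserve price from all values, and add it back to the prices.

Some block is unsold, and $l$ values it at least at the reserve price. If $l$ is unmatched, we can therefore match her to it. So we may assume that $l$ buys a block in her own auction.

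Let $A_i$ be the union of $i$'s purchases and $x_i$ her total payment. Summing over the auctions gives
$$x_i\ge\frac{K\mu_i}{u_i},\qquad\frac{v_i(A_i)}{u_i}-x_i\ge\max\Big\{0,\frac{v_i(A_j)}{u_i}-x_j\Big\}.$$
In particular $x_i\le1$, by (5). Give $i$ the bundle $A_i+(1-x_i)Y_i$. It is worth at least $u_i\ge v_i(Z)$ to her. By (5) and the last display, her envy is at most $\theta_i$. The released portion $x_iY_i$ is worth at least $K\mu_i$ to her.

**Placing the last agent.** Form an $n$th bundle $Z'=Z\setminus(B_h\cup\bigcup_iA_i)$, which contains $Z_0$. Initially $h$ has no bundle. Fix $\xi>0$ with $\xi v_i(M)\le\theta_i$ for all $i$.

While the agent without a bundle strictly prefers some bundle to $Z'$, she takes her favorite and evicts its holder. If that bundle is $A_j+\beta Y_j$, reduce $\beta$ to $\max\{0,\beta-\xi\}$. Since $|A_j|\le nK$, nobody strictly prefers a bundle with $\beta=0$ to $Z'$. So the process stops, and the agent without a bundle takes $Z'$.

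A newly taken bundle loses at most $\theta_i$ in value to its holder $i$. It then stays fixed while she holds it, and other bundles only shrink. Hence every agent $i$ has envy at most $\theta_i$.

Finally, add $B_h$ to $h$'s bundle. We have $v_h(B_h)\ge4L\theta_h$ and $v_i(B_h)\le4L\mu_i$. Put $e_h=\theta_h$, and $e_i=5L\mu_i$ for $i\ne h$. Let $P$ be the unallocated portion. All of $Z$ is allocated, and:

- each agent $i$ has envy at most $e_i$ and values each small good at most $e_i$;
- $v_i(P)\ge Le_i$ for $i\ne h$;
- $h$ has advantage at least $3Le_h$ over every other bundle.

### Step 2. Sampling the bundles

We enlarge the pool so that agreement on the pool will imply agreement on the bundles.

Call the portion of small goods now in a bundle its *core*. In this step cores only shrink. We add everything removed from them to $P$. Portions later spent from the pool remain counted in $P$, so $P$ only grows. Each agent has an *account* that receives an $\varepsilon/n$ fraction of the initial pool and of every addition.

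For this step only, agent $i$ adds a bonus $e_i$ to her value for the bundle she held after Step 1. With these bonuses there is no envy, and we maintain this property.

The *level* of agent $j$ is $\ell=\lfloor\log_2v_j(P)\rfloor$. While some agent $j$ has not sampled her current bundle at her current level $\ell$, do the following.

1. For each $i\ne j$, remove two portions from the core, each of $v_j$-value $c2^\ell$. Take the first from the goods with the highest ratios $v_i(g)/v_j(g)$, and the second from those with the lowest. If too little remains, remove all of it.
2. Only $j$ can now have envy, and it is at most $2nc2^\ell$. Choose $D$ proportional to her account with $v_j(D)=2nc2^\ell$. Apply Lemma 5 with $d_j=1$ and all other $d_i=0$, paying at most $nD$ from her account. Call these additions *repair portions*. They do not join the cores.

An agent samples at most $n$ times per level. Her total spending through level $\ell$, in her own valuation, is at most
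$$\sum_{\ell'\le\ell}2n^3c2^{\ell'}=\frac\varepsilon n2^\ell\le\frac\varepsilon nv_j(P).$$
So her account suffices. Levels never decrease and are bounded, so the process terminates. The repair portions total at most $\varepsilon P$.

Drop the bonuses. Rescale each $v_i$, together with $e_i$, so that $\max\{v_i(P),Le_i\}=1$. Now all envy, and the value of every small good, is at most $1/L$.

Call $i$ *active* if $v_i(P)=1$. Only $h$ can be inactive. In that case her bundle from Step 1 has lost less than 1 in her valuation. Any other bundle gains less than 1, however $P$ is distributed. So she still holds that bundle, and keeps advantage at least 1 through Step 4. We then leave her and her bundle unchanged for the rest of the proof.

Since every agent has sampled her final bundle at her final level, we have the following.

**(S)** If $j$ is active and $i\ne j$, then for every good $g$ in $j$'s core there are portions $S^-,S^+\le P$ with $v_j(S^\pm)\ge c/2$ and
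$$\frac{v_i(S^-)}{v_j(S^-)}\le\frac{v_i(g)}{v_j(g)}\le\frac{v_i(S^+)}{v_j(S^+)}.$$

### Step 3. Forming classes

Put $p(g)=\max_iv_i(g)$, with the maximum over all agents. Then $p(P)\le n$. Let $\alpha=\exp(1/n^2)$ and $\lambda=\exp(1/n)$, so $\lambda^4=\kappa$.

**Claim.** There are a partition of the active agents into classes and a function $f$ on the small goods with the following properties, where $w_i(g)=\max\{v_i(g),f(g)\}$.

(a) $f\ge\delta p$ and $f(P)\le9n\delta=c/(4n)$.

(b) If $i,j$ are in the same class and $v_j(g)>f(g)$, then $\lambda^{-1}\le v_i(g)/v_j(g)\le\lambda$.

(c) Any two agents in different classes can be named $i,j$ so that some portion $S\le P$ has $w_i(S)=\delta$ and $w_j(S)\le\delta/\alpha$.

*Proof.* Start with singleton classes and $f=\delta p$. Let $P_{ij}$ be the part of $P$ on goods with $w_i>\alpha w_j$. While some $i,j$ in different classes satisfy $w_i(P_{ij})<\delta$ and $w_j(P_{ji})<\delta$, merge their classes and update $f$ twice:

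- raise $f$ to $\max\{w_i,w_j\}$ wherever these differ by a factor greater than $\alpha$;
- multiply $f$ by $\lambda$ everywhere.

Property (c) holds at termination. There are fewer than $n$ merges, so $f(P)\le\lambda^n(n\delta+2n\delta)\le9n\delta$. This gives (a).

After the first update, $w_i$ and $w_j$ are within a factor $\alpha$ everywhere. Raising $f$ preserves this. Thus, just before each multiplication, the functions $w$ of any two classmates are within a factor $\alpha^n=\lambda$. If $v_j(g)>\lambda f(g)$ at that moment, every classmate $i$ has $w_i(g)>f(g)$, and hence $w_i(g)=v_i(g)$. So (b) holds after the multiplication. ∎

For a class $G$, define the size $s_G(g)=\max_{i\in G}v_i(g)$. Call a small good *common for $G$* if
$$s_G(g)\ge\delta p(g)\qquad\text{and}\qquad v_i(g)\ge s_G(g)/\kappa\ \text{ for all }i\in G.$$
By (a) and (b), $g$ is common for $G$ whenever $v_j(g)>f(g)$ for some $j\in G$.

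Every good $g$ in the core of an agent $j\in G$ is also common for $G$. Indeed, (S) gives $p(g)\le(2/c)v_j(g)$, which implies the first condition. For $i\in G$ and $S\le P$, property (b) gives
$$v_i(S)\le\lambda v_j(S)+f(P),\qquad v_j(S)\le\lambda v_i(S)+f(P).$$
For $S=S^\pm$ we have $f(P)\le v_j(S)/(2n)$. Hence (S) gives $\lambda^{-2}\le v_i(g)/v_j(g)\le\lambda^2$, which implies the second condition.

### Step 4. Dividing the pool

By *$t$ units of money* we mean the portion $tP$. It is worth $t$ to every active agent. Let $H(g)$ be the set of active agents $i$ with $v_i(g)>f(g)$.

Agent $j$ *cashes* a portion $S$ as follows. For each good $g$, she receives the amount $S(g)$ of it if $j\in H(g)$, and receives $f(g)S(g)$ units of money otherwise. The result is worth exactly $w_j(S)$ to her, and at most $w_i(S)$ to any active agent $i$.

We make three kinds of additions, each envy-free among the active agents.

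**Tests.** Put $\omega=1/(4n^3)$. For each pair of agents in different classes, take $i,j,S$ from (c) and put $t=(w_i(S)+w_j(S))/2$. Every active agent takes the better of two options: cashing $\omega S$, or receiving $\omega t$ units of money.

Agent $i$ takes the first option and $j$ the second. Each gains advantage at least $\omega\delta(1-1/\alpha)/2\ge\sigma$ over the other. Apart from money, all tests together hand out a portion $F\le P/8$.

**Equal division.** Let $W=(1-2\varepsilon)P-F\ge P/2$. Every active agent cashes the portion that has amount $W(g)/|H(g)|$ when $H(g)\ne\emptyset$, and zero otherwise. This distributes $W$ on all goods with $H(g)\ne\emptyset$. Each active agent gains value at least $(1-f(P))/(2n)\ge\sigma$.

**The dump.** Let $W_0$ be the rest of $W$. An active agent who values $W_0$ most receives it, and her bundle is called the *dump*. Every other active agent receives money equal to this maximum value, which is at most $f(W_0)$.

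Each agent has received at most $\delta+f(P)\le10n\delta$ units of money. The total is at most $\varepsilon$. So the portion $2\varepsilon P$ left out of $W$ covers both the money and the repair portions.

Now remove from each active agent $j$ all parts of her money and repair portions on goods with $j\notin H(g)$. Together with everything still unallocated, these form a portion $W'\le2\varepsilon P$. Divide each good of $W'$ equally among $H(g)$, or put it in the dump if $H(g)=\emptyset$.

On goods with $i\in H(g)$, agent $i$ loses nothing and gains at least as much as anyone else. On the other goods $v_i\le f$. So her advantage over any bundle drops by at most $2f(W')\le36n\varepsilon\delta$.

Put $\tau=\sigma/(100n)$. Our constants satisfy $1/L+36n\varepsilon\delta+r\le\tau$. We now have a complete fractional allocation in which:

- envy within a class is at most $\tau-r$;
- every agent has advantage at least $\sigma-\tau$ over every bundle outside her class, where an inactive agent is regarded as alone;
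- in each bundle of an active class $G$, other than the dump, all small goods are common for $G$.

### Step 5. Rounding

For each active class $G$, remove portions of common goods from its bundles in nondecreasing order of $s_G$, until their total size is $r$. Call the removed portion $R_G$. No good in $R_G$ is larger than a common good remaining in these bundles. Every agent values $R_G$ at most $r/\delta=\sigma/20$. Envy within $G$ is now at most $\tau$.

We next remove this envy. The equal division gave each member of $G$ at least the portion $D$ that equals $P/(2n)$ on goods with $G\subseteq H(g)$ and is zero elsewhere. By (b), these goods include all those with $v_i(g)>\lambda f(g)$ for some $i\in G$. Hence
$$v_i(D)\ge\frac{1-\lambda f(P)}{2n}\ge\frac1{3n}\qquad(i\in G).$$
Each bundle of $G$ still contains $D'=\max\{D-R_G,0\}$, and $v_i(D')\ge1/(4n)$ for $i\in G$.

Apply Lemma 5 to $G$ and $D'$, with $d_i=4n\tau$. It gives a permutation and amounts $0\le t_j\le4n^2\tau<1$. Add $(t_j-\bar t)D'$ to bundle $j$, where $\bar t$ is the mean of these amounts. This is feasible, conserves all goods and removes all envy within $G$. It changes any agent's value for any bundle by at most $2n\tau=\sigma/50$.

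Put $E=4n^2/L$. Apply Lemma 6 to the small goods, treating the bundles and the portions $R_G$ as at most $2n$ parts. Every value changes by at most $E/2$, and supports do not grow. So envy within $G$ is at most $E$, every good in $R_G$ has size at most $1/L\le E$, and
$$s_G(R_G)\ge r/8-E/2\ge165n^3E.$$
Apply Lemma 7 to each active class $G$ with the goods $R_G$. If the dump belongs to $G$, use it as the prescribed bundle. Otherwise prescribe any bundle of $G$. All goods are now allocated integrally.

### Verification

**Between classes there is no envy.** Before Lemma 7 is applied, Step 5 changes each bundle's value to any agent by at most
$$b=\sigma/20+\sigma/50+E/2.$$
Lemma 7 then adds at most $\sigma/20+E/2$. Each agent's final envy toward the bundle she held after Step 4 is at most $3E$. So her final advantage over any bundle outside her class is at least
$$\sigma-\tau-2b-(\sigma/20+E/2)-3E>0.$$

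**Within a class $G$, EF$k$X holds.** The prescribed bundle is unenvied. Consider any other bundle $j$. All its small goods are common for $G$. They all have size at least $\gamma_j$: for goods added by Lemma 7 this is the definition of $\gamma_j$, and the other small goods are at least as large as every good of $R_G$. So each is worth at least $\gamma_j/8$ to every member of $G$.

Any $k$ goods of this bundle include at least $k-|Z|\ge24$ small goods. Deleting them removes value at least $3\gamma_j$, which by Lemma 7 eliminates all envy toward the bundle. This proves Theorem 1. ∎
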